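\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[shortlabels]{enumitem}
\setlist[enumerate,1]{label=(\roman*)}
\usepackage[round]{natbib}
\usepackage[margin=1.25in]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{alg}{Algorithm}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cR}{\mathcal{R}}
\DeclareMathOperator{\E}{E}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\Tr}{Tr}

\title{Can Matroid Bases Be Counted without Randomness? A Barrier from Identity Testing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The bases of a matroid can be counted approximately in randomized polynomial time. Deterministic algorithms provably fail when they see only an independence oracle, but that argument says nothing about a matroid given by a matrix. We show that the explicit problem is at least as hard to derandomize as identity testing for symbolic determinants. Over the rationals or any fixed finite field, a deterministic polynomial-time approximation within a factor $2^{m^{1-\delta}}$ on $m$ elements would solve Edmonds' problem in polynomial time. It would also imply that NP has no formulas of any fixed polynomial size. The same holds for the Tutte polynomial at all rational $X,Y\ge1$ with $(X-1)(Y-1)<1$. The formula lower bound also follows from an algorithm for transversal matroids.

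\medskip

\noindent
\textbf{Keywords:} approximate counting, derandomization, matroid, polynomial identity testing, Tutte polynomial.

\medskip

\noindent
\textbf{MSC codes:} 05B35, 68Q17, 68W20, 68W25.
\end{abstract}

\section{Introduction}

Approximate counting often relies on simulation. One runs a Markov chain on the objects to be counted and recovers their number from the samples. \citet{ALOV2024} proved that this method counts the bases of any matroid to any relative accuracy in polynomial time. For several other counting problems, deterministic algorithms have since replaced simulation in much of the range where it works. Can they do so for matroids?

The answer depends on how the matroid is given. If an algorithm can only ask whether a set is independent, then it needs randomness \citep{AzarBroderFrieze1994}. The proof hides information in sets that the algorithm never queries. In applications, however, the matroid comes as a matrix or a graph, and nothing is hidden. The basic example is a binary matrix, whose bases are the information sets of a linear code. To our knowledge, neither a deterministic approximation scheme nor a complexity-theoretic obstacle to one was known in this setting.

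This paper supplies the obstacle. We show that any deterministic algorithm for the explicit problem, even a very inaccurate one, would remove the randomness from the standard test of whether a symbolic determinant vanishes. It would also estimate the acceptance probability of every Boolean formula.

The difficulty in proving this is that a computation reads each random bit many times, whereas one element of a matroid changes the rank by at most one. We therefore store each bit in the number of vectors sampled from a large block. Below a threshold, the block contributes nothing to a designated subspace. Slightly above the threshold, it contributes the whole subspace. The number of sampled vectors fluctuates on a scale much wider than the transition, so the block acts as one fair coin that controls many dimensions at once. The outcome of the computation then appears as a difference of two expected ranks. We recover an expected rank from counts of bases by adding nearly generic vectors, under which the codimension is close to an explicit finite-state Markov chain.

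We obtain three results. First, estimating the probability that a matrix depending affinely on random bits is nonsingular reduces to approximating the number of bases of a matrix over the same field (Theorem~\ref{thm:main}). A factor $2^{m^{1-\delta}}$ on $m$ elements suffices for any fixed $\delta>0$, whereas the factor $2^m$ is trivial. The reduction extends to the Tutte polynomial throughout the part of the quadrant $X,Y\ge1$ that lies below the hyperbola $(X-1)(Y-1)=1$. On the hyperbola itself, the polynomial has a closed form.

Second, the obstacle is not special to linear algebra. Estimating the acceptance probability of a Boolean formula reduces to approximately counting the bases of a transversal matroid (Theorem~\ref{thm:transversal}). These are the largest matchable subsets of one side of a bipartite graph.

Third, for the expected rank of a random set of columns we prove reductions in both directions (Theorem~\ref{thm:rank}). This quantity can be estimated in deterministic polynomial time if and only if the nonsingularity probability can.

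Our results are reductions, and they do not rule out a deterministic scheme. Such a scheme exists if promise-BPP equals promise-P, so an unconditional impossibility proof would separate P from NP. We also do not prove that counting bases is complete for promise-BPP. What we show is that a deterministic scheme would settle two central problems of complexity theory: Edmonds' problem would be in P, and NP would have no formulas of any fixed polynomial size (Corollary~\ref{cor:consequences}).

\subsection{Related literature}

Our paper belongs to the literature on counting in matroids. Exact counting of bases is \#P-complete for transversal matroids \citep{ColbournProvanVertigan1995} and for representable matroids \citep{Snook2012}. \citet{AOV2021} give a deterministic approximation within a factor exponential in the rank. \citet{ALOV2024} give fully polynomial randomized approximation schemes for bases and for the random cluster model with cluster weight at most one, and \citet{OpenAI2026} gives one for the common bases of two matroids. \citet{GoldbergJerrum2013} study the Tutte polynomial of binary matroids at cluster weights above one. The closest earlier result is the oracle lower bound of \citet{AzarBroderFrieze1994}. We instead allow the algorithm to read the whole input.

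Deterministic counting methods include correlation decay \citep{Weitz2006} and polynomial interpolation \citep{Barvinok2016}. See \citet{YinZhang2026} for recent work beyond bounded degree. Our results show what an extension of any such method to binary or transversal matroids would entail.

The target of our reduction comes from algebraic complexity. \citet{Edmonds1967} asked for an efficient way to decide whether a matrix of linear forms is singular, and random substitution solves the problem \citep{Lovasz1979,Zippel1979,Schwartz1980}. \citet{KabanetsImpagliazzo2004} and \citet{MurrayWilliams2018} show that derandomization implies circuit lower bounds. Our proofs use several known tools: small-bias sets \citep{NaorNaor1993,AGHP1992}, span programs \citep{KarchmerWigderson1993}, the threshold scheme of \citet{Shamir1979}, the removal of negations on a slice \citep{Berkowitz1982}, and the stretching of matroids \citep{JaegerVertiganWelsh1990}. The new steps are the simulation of shared random bits by independent matroid elements and the recovery of expected ranks from approximate counts.

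\section{Counting problems and randomized tests}
\label{sec:problems}

In this section, we define the problems and state the main results. Sections~\ref{sec:rank} and~\ref{sec:tests} describe the reduction, Section~\ref{sec:consequences} gives its consequences, and the appendices contain the proofs of the individual steps.

\subsection{Matroids and approximation}

Throughout, $\F$ is either $\Q$ or a fixed finite field. Let $M$ be a matrix over $\F$ with $m$ labeled columns, which may be zero or repeated. Write $r(A)$ for the rank of a set $A$ of columns and $r(M)$ for the rank of $M$. The Tutte polynomial is
\begin{equation}
 T_M(X,Y)\coloneqq\sum_{A}(X-1)^{r(M)-r(A)}(Y-1)^{|A|-r(A)},
 \label{eq:tutte}
\end{equation}
with $0^0=1$. Its values at $(1,1)$, $(2,1)$, and $(1,2)$ count bases, independent sets, and spanning sets, respectively. We consider the region
\begin{equation*}
 \cR\coloneqq\{(X,Y)\in\Q^2: X\ge1,\ Y\ge1,\ (X-1)(Y-1)<1\}.
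\end{equation*}
A bipartite graph with $m$ left vertices defines a transversal matroid. Its independent sets are the sets of left vertices that some matching covers.

For $\delta\in(0,1)$, a \emph{$\delta$-approximation} of a positive quantity attached to an $m$-element matroid is a rational number within a factor $2^{m^{1-\delta}}$ of that quantity.

\subsection{Determinant tests}
\label{subsec:tests}

A \emph{determinant test} $\mathbf A$ consists of square matrices $A_0,\dots,A_n$ of equal size over $\F$. Its acceptance probability is
\begin{equation*}
 p(\mathbf A)\coloneqq\Pr\bigl(\det A(x)\ne0\bigr),
 \qquad A(x)\coloneqq A_0+\sum_{i=1}^n x_iA_i,
\end{equation*}
where $x$ is uniform on $\{0,1\}^n$. The acceptance probability of a Boolean formula over $\{\wedge,\vee,\neg\}$ is also taken with uniform inputs.

Determinant tests can use random field elements in place of bits. Over $\Q$, the sum $\sum_{j<\ell}2^jx_j$ is uniform on $2^\ell$ values. Over a finite field, the same is true of $\sum_{j<\ell}x_j\beta_j$, where the $\beta_j$ form a basis of an extension $\K$ of degree $\ell$. A matrix over $\K$ is nonsingular exactly when it is nonsingular as an $\F$-linear map. We only need logarithmic $\ell$, so we can construct $\K$ by exhaustive search.

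To \emph{estimate} a number attached to an instance means to compute it within a given additive error $\epsilon\in(0,1)$. We count $1/\epsilon$ as part of the input size. One problem \emph{reduces} to another if a deterministic polynomial-time algorithm solves the first with an oracle for the second.

\subsection{Main results}

\begin{thm}[Represented matroids]
\label{thm:main}
Fix $\delta\in(0,1)$ and $(X,Y)\in\cR$. Estimating the acceptance probability of a determinant test over $\F$ reduces to computing a $\delta$-approximation of $T_M(X,Y)$ for matrices $M$ over $\F$. In particular, it reduces to computing a $\delta$-approximation of the number of bases.
\end{thm}

\begin{thm}[Transversal matroids]
\label{thm:transversal}
Fix $\delta\in(0,1)$. Estimating the acceptance probability of a Boolean formula reduces to computing a $\delta$-approximation of the number of bases of a transversal matroid given by a bipartite graph.
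\end{thm}

\begin{thm}[Expected rank]
\label{thm:rank}
The following problems reduce to each other: estimating the acceptance probability of a determinant test over $\F$, and estimating $\E\, r(A)$ for a uniformly random set $A$ of columns of a matrix over $\F$.
\end{thm}

\section{From counting to expected rank}
\label{sec:rank}

We first show that approximate counts determine expected ranks. The randomness in this section belongs to the quantities that we compute. Every algorithm is deterministic.

\subsection{Poisson families}

A \emph{Poisson family} $\cF$ in $\F^d$ is a finite list of vectors $v_e$ with rates $\lambda_e=k_e/R$, where the positive integers $k_e$ and $R$ are written in unary. Its \emph{sample} $S$ is the multiset that contains each $v_e$ an independent Poisson number of times, with mean $\lambda_e$. Let $\Lambda\coloneqq\sum_e\lambda_e$ be the total rate. For $q\in[0,1)$, define
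\begin{equation*}
 C(S)\coloneqq d-\rk S,\qquad Z_q(\cF)\coloneqq\E\, q^{C(S)}.
\end{equation*}
Thus $Z_0(\cF)$ is the probability that the sample spans $\F^d$.

\subsection{A finite-state chain for the codimension}

Put $z\coloneqq1/|\F|$ if $\F$ is finite and $z\coloneqq0$ if $\F=\Q$. The \emph{reference chain} on the nonnegative integers moves from $c\ge1$ to $c-1$ with probability $1-z^c$ and otherwise stays at $c$. The state $0$ is absorbing. Over a finite field, this chain is the codimension of a subspace to which we add independent uniform vectors. We cannot list all vectors of $\F^d$, but a short list gives almost the same transitions.

\begin{prop}[Nearly generic vectors]
\label{prop:generic}
Given $d\ge1$ and $\eta\in(0,1)$, we can construct in time polynomial in $d/\eta$ a list $G(d,\eta)$ in $\F^d$ whose uniform element $g$ satisfies
\begin{equation}
 |\Pr(g\in U)-z^c|\le\eta
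 \label{eq:generic}
\end{equation}
for every affine subspace $U$ of codimension $c\ge1$.

Let $g_1,\dots,g_k$ be independent draws from any list satisfying \eqref{eq:generic}. For a subspace $U$ of codimension $c$ and fixed vectors $s_j$, the codimension of $U+\spn\{g_j+s_j:j\le k\}$ is within $k\eta$ in total variation of the reference chain after $k$ steps from $c$.
\end{prop}

Property \eqref{eq:generic} passes to the image of the list under a surjective linear map, because taking preimages preserves codimension.

\subsection{Recovering the expected rank}

A count of bases gives the probability that a sample spans and has exactly $d$ elements. By appending nearly generic coordinates, we can ask for any larger number of elements instead. Summing over that number gives $Z_0$. Other points of $\cR$ give $Z_q$ after a change of weights.

\begin{prop}[Spanning probabilities]
\label{prop:spanning}
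Fix $\delta\in(0,1)$ and $(X,Y)\in\cR$, and let $q\coloneqq(X-1)(Y-1)$. Estimating $Z_q(\cF)$ reduces to computing a $\delta$-approximation of $T_M(X,Y)$.
\end{prop}

We next add nearly generic vectors at unit rate. The time needed to fill the space is the codimension plus a known constant, in expectation and up to a small error. Integrating $1-Z_q$ over time therefore reveals the expected codimension.

\begin{prop}[Expected codimension]
\label{prop:codimension}
Fix a rational $q\in[0,1)$. Estimating $\E\rk S$ for a Poisson family reduces to estimating $Z_q$.
\end{prop}

Appendix~\ref{app:rank} proves these three propositions.

\section{From expected rank to determinant tests}
\label{sec:tests}

We now make the expected rank carry out a randomized computation.

\subsection{Shared random bits}

A \emph{monotone span program} consists of a vector space $V$ over $\F$, subspaces $W_0,\dots,W_N$ given by bases, and a target $t\in V$. On input $x\in\{0,1\}^N$, its available space is
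\begin{equation*}
 W(x)\coloneqq W_0+\sum_{i:x_i=1}W_i,
\end{equation*}
and it accepts if $t\in W(x)$.

A Poisson family cannot include a basis of $W_i$ as a single unit. We instead give bit $i$ a private space $U_i$ of large dimension $L$ and sample nearly generic vectors of $W_i\oplus U_i$ at total rate $L$. If noticeably fewer than $L$ vectors arrive, their private components are independent, and no nonzero combination lies in $V$. If noticeably more than $L+\dim W_i$ arrive, they span $W_i\oplus U_i$. The count has standard deviation $\sqrt L$, so for large $L$ each case has probability close to one half.

\begin{prop}[Simulation of shared bits]
\label{prop:bits}
Estimating the probability that a monotone span program accepts a uniform input reduces to estimating $\E\rk S$ for Poisson families.
\end{prop}

\subsection{Negations}

A determinant test is not monotone. However, on inputs with exactly $h$ ones, $x_i=0$ holds exactly when at least $h$ of the other inputs equal one \citep{Berkowitz1982}. The middle slice has inverse polynomial probability, which our precision can resolve.

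\begin{prop}[Removal of negations]
\label{prop:negations}
Estimating the acceptance probability of a determinant test reduces to estimating the acceptance probability of a monotone span program.
\end{prop}

Appendix~\ref{app:tests} proves both propositions. Together with Section~\ref{sec:rank}, they give the following procedure.

\begin{alg}[Estimating a determinant test by counting]
\label{alg:reduction}
Given $\mathbf A$ and $\epsilon$, carry out these steps.
\begin{enumerate}
 \item Construct two monotone span programs whose acceptance probabilities determine $p(\mathbf A)$ to the required accuracy (Proposition~\ref{prop:negations}).
 \item Approximate each acceptance probability by a difference of two expected ranks (Proposition~\ref{prop:bits}).
 \item Approximate each expected rank by a Riemann sum of values of $Z_q$ (Proposition~\ref{prop:codimension}).
 \item Obtain these values from the counting oracle (Proposition~\ref{prop:spanning}).
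\end{enumerate}
\end{alg}

The algorithm composes four polynomial-time reductions, which proves Theorem~\ref{thm:main}. Appendix~\ref{app:other} proves Theorems~\ref{thm:transversal} and~\ref{thm:rank}.

\section{Consequences of deterministic counting}
\label{sec:consequences}

Edmonds' problem over $\F$ is to decide, given square matrices $B_1,\dots,B_n$, whether $\det(\sum_j\xi_jB_j)$ is the zero polynomial in the variables $\xi_j$.

\begin{cor}
\label{cor:consequences}
Suppose that, for some $\delta\in(0,1)$ and $(X,Y)\in\cR$, a deterministic polynomial-time algorithm computes a $\delta$-approximation of $T_M(X,Y)$ for all matrices over $\F$. Then the following statements hold.
\begin{enumerate}
 \item\label{item:edmonds} Edmonds' problem over $\F$ is in $\mathrm P$.
 \item\label{item:formulas} The acceptance probability of a Boolean formula can be estimated in deterministic polynomial time.
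 \item\label{item:lower} For every $k$, some language in $\mathrm{NP}$ has no formulas of size $n^k$.
\end{enumerate}
Statements~\ref{item:formulas} and~\ref{item:lower} also follow from a deterministic polynomial-time $\delta$-approximation of the number of bases of transversal matroids.
\end{cor}

\begin{proof}
For \ref{item:edmonds}, let the matrices have size $k$. Substitute independent values from a set of at least $4k$ elements, encoded by bits as in \S\ref{subsec:tests}. The resulting test accepts with probability zero if the determinant is the zero polynomial. Otherwise, it accepts with probability at least $3/4$ by the Schwartz--Zippel lemma. Theorem~\ref{thm:main} separates these cases.

For \ref{item:formulas}, replace $\neg a$, $a\wedge b$, and $a\vee b$ by $1-a$, $ab$, and $1-(1-a)(1-b)$. We obtain an arithmetic formula of linear size with the same values on $\{0,1\}^n$. By \citet{Valiant1979}, every arithmetic formula is the determinant of an efficiently constructible matrix whose entries are constants and variables. Now apply Theorem~\ref{thm:main}. In the transversal case, apply Theorem~\ref{thm:transversal}.

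For \ref{item:lower}, we use \citet[Theorem~1.1]{MurrayWilliams2018} for the class of formulas. It gives \ref{item:lower} under the following hypothesis: for some $\alpha\in(0,1)$, an algorithm running in time $O(2^{(1-\alpha)n})$ distinguishes unsatisfiable formulas of size $2^{\alpha n}$ on $n$ inputs from those that accept a constant fraction of inputs. By \ref{item:formulas}, this hypothesis holds for small $\alpha$.
\end{proof}

For comparison, the classical lower bound for explicit De Morgan formulas is $n^{3-o(1)}$ \citep{Hastad1998}. Our reductions are polynomial, so slower counting algorithms have consequences too. Quasi-polynomial time, or time $2^{n^{o(1)}}$ on inputs of length $n$, would give \ref{item:edmonds} and \ref{item:formulas} with a time bound of the same type.

\section{Conclusion}

Randomized algorithms count matroid bases efficiently, and the oracle lower bound leaves open whether an explicit representation makes the randomness easy to remove. We showed that removing it would derandomize determinant tests. This holds over every fixed finite field and over the rationals, for very crude approximations, and at every point of $\cR$. Transversal matroids already encode Boolean formulas, and estimating the expected rank of a random set of columns is equivalent to estimating determinant tests.

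Two questions remain. We do not know whether counting the bases of a binary matroid is complete for promise-BPP. Our construction also does not produce graphic or cographic matroids, so it places no obstacle in the way of deterministic algorithms for forests or network reliability. It does show that such an algorithm must either use more than binary representability or prove the lower bounds of Corollary~\ref{cor:consequences}.

\appendix

\section{Proofs for Poisson families}
\label{app:rank}

\subsection{Nearly generic vectors}

\begin{proof}[Proof of Proposition~\ref{prop:generic}]
For $\F=\Q$, take the vectors $(a,a^2,\dots,a^d)$ with $a=1,\dots,\lceil d/\eta\rceil$. A proper affine subspace lies in an affine hyperplane. The equation of that hyperplane is a nonconstant polynomial in $a$ of degree at most $d$, which gives \eqref{eq:generic}.

For finite $\F$, we use the powering construction of \citet{AGHP1992}. Let $\K$ be the smallest extension with $|\K|\ge d/\eta$, and let $\Tr:\K\to\F$ be the trace. Take
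\begin{equation*}
 g=\bigl(\Tr(ba),\Tr(ba^2),\dots,\Tr(ba^d)\bigr),\qquad(a,b)\in\K^2.
\end{equation*}
For nonzero $u\in\F^d$, we have $u\cdot g=\Tr(b\sum_ju_ja^j)$. Conditional on $a$, this value is uniform on $\F$ unless $a$ is one of the at most $d$ roots of $\sum_ju_ja^j$. Hence $|\E\chi(u\cdot g)|\le\eta$ for a nontrivial additive character $\chi$. If $U=s+U_0$, where $U_0$ is a subspace of codimension $c$, then
\begin{equation*}
 \Pr(g\in U)=z^c\sum_{u\in U_0^\perp}\chi(-u\cdot s)\E\chi(u\cdot g).
\end{equation*}
The term $u=0$ contributes $z^c$. The other $z^{-c}-1$ terms contribute at most $\eta$ in total absolute value. This proves \eqref{eq:generic}.

For the second claim, suppose the current span has codimension $c'\ge1$. Adding $g_j+s_j$ leaves it unchanged exactly when $g_j$ lies in a given translate of it. By \eqref{eq:generic}, the conditional probability of this event is within $\eta$ of $z^{c'}$. We can therefore couple the codimension with the reference chain so that each step separates them with probability at most $\eta$.
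\end{proof}

\subsection{Spanning probabilities}

\paragraph{Improving the accuracy}
The Tutte polynomial is multiplicative over direct sums. Apply a $\delta$-approximation to the direct sum of $k$ copies of $M$ and take the $k$th root. The result is within a factor $2^{m^{1-\delta}k^{-\delta}}$ of $T_M(X,Y)$. For $k\ge(m/\epsilon)^{1/\delta}$, this factor is at most $2^\epsilon\le1+\epsilon$. We may thus assume that the oracle has any inverse polynomial relative error.

\paragraph{Replacing Poisson counts by coins}
Let $0<p\le1/2$. Replace an entry of rate $\lambda$ by $\lceil\lambda/p\rceil$ copies, and keep each copy independently with probability $p$. Since $e^{-p-p^2}\le1-p\le e^{-p}$, the probability of keeping no copy is $e^{-\lambda'}$ with $\lambda\le\lambda'\le(\lambda+p)(1+p)$. Therefore
\begin{equation}
 |e^{-\lambda}-e^{-\lambda'}|\le e^{-\lambda}(p+\lambda p+p^2)\le2p.
 \label{eq:coins}
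\end{equation}
A span depends only on which entries occur. For a family with $m_0$ entries, the span of the kept copies is thus within $2m_0p$ in total variation of $\spn S$.

\begin{proof}[Proof of Proposition~\ref{prop:spanning}]
Suppose first that $(X,Y)=(1,1)$, so $q=0$. For any Poisson family in $\F^d$, let $M$ contain $k_e$ copies of each $v_e$. We may regard each column of $M$ as having rate $1/R$. If $r(M)<d$, the sample is never a basis of $\F^d$. Otherwise,
\begin{equation}
 \Pr(S\text{ is a basis of }\F^d)=e^{-\Lambda}R^{-d}\,T_M(1,1),
 \label{eq:basis}
\end{equation}
where we count the elements of $S$ with multiplicity. The oracle therefore gives this probability to any inverse polynomial relative error.

Set $H\coloneqq\lceil4\Lambda/\epsilon\rceil$ and $\eta\coloneqq\epsilon/(16H)$. For $1\le D\le H$, define a family in $\F^d\oplus\F^D$ with entries $(v_e,g)$ for $g\in G(D,\eta)$ and rates $\lambda_e/|G(D,\eta)|$. For $D=0$, use $\cF$. The sample of this family is $S$ with an independent mark $g$ attached to each element. Let $P_D$ be the probability that it is a basis of $\F^{d+D}$.

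This event requires $|S|=d+D$ and $C(S)=0$. Condition on such an $S$, choose $d$ of its elements that form a basis of $\F^d$, and condition also on their marks. The quotient by these $d$ marked vectors is naturally $\F^D$. The other $D$ vectors have images $g_j+s_j$, where the $s_j$ are fixed and the marks $g_j$ remain independent. By Proposition~\ref{prop:generic}, these images span with probability within $D\eta$ of
\begin{equation*}
 \pi_D\coloneqq\prod_{j=1}^D(1-z^j)\ge\prod_{j=1}^\infty(1-2^{-j})>\frac14.
\end{equation*}
Summing over $D$ and applying Markov's inequality gives
\begin{equation*}
 \left|\sum_{D=0}^H\frac{P_D}{\pi_D}-Z_0(\cF)\right|
 \le4H\eta+\Pr(|S|>d+H)\le\frac\epsilon2.
\end{equation*}
In particular, the sum is at most two. Computing each $P_D$ to relative error $\epsilon/4$ by \eqref{eq:basis} proves this case.

Now suppose $(X,Y)\ne(1,1)$. The dual matroid satisfies $T_{M^*}(X,Y)=T_M(Y,X)$, and Gaussian elimination gives a matrix for it. We may therefore assume $Y>1$. Let $M^{(k)}$ be the $k$-stretch of $M$, obtained by dualizing, replacing each column by $k$ copies, and dualizing again. Put
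\begin{equation*}
 \sigma_k\coloneqq1+X+\dots+X^{k-1},\qquad
 Y_k\coloneqq1+\frac{Y-1}{\sigma_k},\qquad
 p_k\coloneqq1-\frac1{Y_k}.
\end{equation*}
The stretching identity \citep{JaegerVertiganWelsh1990} states that
\begin{equation*}
 T_{M^{(k)}}(X,Y)=\sigma_k^{m-r(M)}\,T_M(X^k,Y_k).
\end{equation*}
Since $(X^k-1)(Y_k-1)=q$, definition \eqref{eq:tutte} gives
\begin{equation}
 T_M(X^k,Y_k)=(Y_k-1)^{-r(M)}\,Y_k^m\,\E\, q^{r(M)-r(A)},
 \label{eq:cluster}
\end{equation}
where $A$ contains each column independently with probability $p_k$.

We have $p_k=(Y-1)/(\sigma_k+Y-1)$, $\sigma_k\ge k$, and $\sigma_{k+1}\le(X+1)\sigma_k$. Let $\cF$ have $m_0$ entries, and put $\rho\coloneqq\min\{p_1/2,\epsilon/(4m_0)\}$. The least $k$ with $p_k\le\rho$ satisfies $k=O(1/\rho)$ and $p_k\ge\rho/(X+1)$. Let $M$ contain $\lceil\lambda_e/p_k\rceil$ copies of each $v_e$. Both $M$ and $M^{(k)}$ have polynomial size. Using \eqref{eq:cluster} and multiplying by $q^{d-r(M)}$, we compute $\E\, q^{d-r(A)}$ within $\epsilon/2$. By \eqref{eq:coins}, this expectation is within $2m_0p_k\le\epsilon/2$ of $Z_q(\cF)$.
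\end{proof}

\subsection{Expected codimension}

\begin{proof}[Proof of Proposition~\ref{prop:codimension}]
Let $\theta\coloneqq\max\{q,1/2\}$ and $a_j\coloneqq(1-q^j)/(1-z^j)$ for $j\ge1$. Then $|a_j-1|\le2\theta^j$. Choose the least $h\ge1$ with $2\theta^h/(1-\theta)\le\epsilon/5$. Append $h$ zero coordinates to all vectors and put $d'\coloneqq d+h$. The sample now has codimension $C+h$, where $C$ is its original codimension.

Let $\Gamma(\kappa)$, $\kappa\ge0$, be the reference chain started at $C+h$ and run on a Poisson clock of unit rate. It spends an exponential time with mean $1/(1-z^j)\le2$ in each state $j=C+h,\dots,1$. The function $\psi(\kappa)\coloneqq\E[1-q^{\Gamma(\kappa)}]$ is nonincreasing, takes values in $[0,1]$, and has integral $\E\sum_{j=1}^{C+h}a_j$. Thus
\begin{equation}
 \left|\int_0^\infty\psi(\kappa)\,d\kappa-\sum_{j=1}^ha_j-\E C\right|\le\frac\epsilon5.
 \label{eq:integral}
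\end{equation}

The absorption time has second moment at most $4d'+4d'^2\le8d'^2$, so $\psi(\kappa)\le8d'^2/\kappa^2$. Set $H\coloneqq\lceil40d'^2/\epsilon\rceil$ and $J\coloneqq\lceil5/\epsilon\rceil$. The integral beyond $H$ is at most $\epsilon/5$. By monotonicity, the sum
\begin{equation}
 \frac1J\sum_{j=1}^{JH}\psi(j/J)
 \label{eq:riemann}
\end{equation}
is within $1/J\le\epsilon/5$ of the integral over $[0,H]$.

Put $\eta\coloneqq\epsilon/(5H^2)$. For each grid point $\kappa=j/J$, form $\cF_\kappa$ by adding the entries of $G(d',\eta)$ to the family, with equal rates summing to $\kappa$. This adds a Poisson number of independent draws, with mean $\kappa$. Proposition~\ref{prop:generic} gives
\begin{equation*}
 |1-Z_q(\cF_\kappa)-\psi(\kappa)|\le\kappa\eta\le\frac{\epsilon}{5H}.
\end{equation*}
Estimating each $Z_q(\cF_\kappa)$ within $\epsilon/(5H)$ therefore gives \eqref{eq:riemann} within $2\epsilon/5$. By \eqref{eq:integral}, we obtain $\E C=d-\E\rk S$ within $\epsilon$. The rates of $\cF_\kappa$ have common denominator $RJ|G(d',\eta)|$, so all queries have polynomial size.
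\end{proof}

\section{Proofs for span programs}
\label{app:tests}

\subsection{Simulation of shared bits}

\begin{proof}[Proof of Proposition~\ref{prop:bits}]
Passing to $V/W_0$, we may assume $W_0=0$. If $t=0$, the program always accepts, so assume $t\ne0$. Let $w\coloneqq\dim V$. We choose positive integers $\ell<L$ and a number $\eta>0$ below.

Work in $V\oplus U_1\oplus\dots\oplus U_N$, where each $U_i$ has dimension $L$. Block $i$ of the family is the image of $G(w+L,\eta)$ under a linear surjection onto $W_i\oplus U_i$, with equal rates summing to $L$. All blocks have the same length, so their rates have a common polynomial denominator. Block $i$ contributes $n_i$ independent draws from a list satisfying \eqref{eq:generic}, where the $n_i$ are independent Poisson variables with mean $L$.

Define $x_i\coloneqq\mathbf 1\{n_i>L\}$. Call block $i$ \emph{good} if either
\begin{enumerate}
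 \item $x_i=0$ and the $U_i$-components of its vectors are linearly independent, or
 \item $x_i=1$ and its vectors span $W_i\oplus U_i$.
\end{enumerate}
If all blocks are good, then
\begin{equation}
 V\cap\spn S=W(x).
 \label{eq:available}
\end{equation}
Indeed, the blocks with $x_i=1$ supply all of $W(x)$. Conversely, consider a linear combination of sampled vectors that lies in $V$. Only block $i$ has components in $U_i$. The part of the combination from block $i$ therefore has zero $U_i$-component. This part vanishes if $x_i=0$ and lies in $W_i$ if $x_i=1$.

We bound the probability that a block is not good. By the Berry--Esseen theorem,
\begin{equation}
 \Pr(x_i=1)=\frac12+O(L^{-1/2}),\qquad
 \Pr(L-\ell<n_i<L+w+\ell)=O\left(\frac{w+\ell}{\sqrt L}\right),
 \label{eq:window}
\end{equation}
with absolute constants.

Suppose $n_i\le L-\ell$. If the first $j-1$ private components are independent, the $j$th depends on them exactly when the $j$th vector lies in a subspace of codimension $L-j+1$. By \eqref{eq:generic}, the block fails with probability at most $\sum_{c>\ell}2^{-c}+L\eta=2^{-\ell}+L\eta$.

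Suppose $n_i\ge L+w+\ell$, and put $c\coloneqq L+\dim W_i$. The reference chain started at $c$ is unabsorbed after $c+\ell$ steps with probability at most $2^{-\ell}$. This is immediate over $\Q$. Over a finite field, it follows because each of the fewer than $z^{-c}$ nonzero functionals annihilates $c+\ell$ uniform vectors with probability $z^{c+\ell}$. By Proposition~\ref{prop:generic}, applied to the first $c+\ell$ draws, the block fails with probability at most $2^{-\ell}+(L+w+\ell)\eta$.

Combining these bounds with \eqref{eq:available} and \eqref{eq:window}, we find that $\Pr(t\in\spn S)$ differs from the acceptance probability by
\begin{equation*}
 O\left(N\left[2^{-\ell}+\frac{w+\ell}{\sqrt L}+(L+w+\ell)\eta\right]\right).
\end{equation*}
Choose $\ell$, then $L$, and then $\eta$ so that this error is at most $\epsilon/2$. All of $\ell$, $L$, and $1/\eta$ can be taken polynomial in $N$, $w$, and $1/\epsilon$.

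Finally, let $\bar S$ be the image of $S$ in the quotient by $\F t$. It is again the sample of a Poisson family. Since $\rk S-\rk\bar S=\mathbf 1\{t\in\spn S\}$, it suffices to estimate both expected ranks within $\epsilon/4$.
\end{proof}

\subsection{Removal of negations}

\paragraph{Threshold attachments}
Consider a monotone span program on $N$ inputs, a vector $v\in V$, a set $I\subset\{1,\dots,N\}$, and an integer $1\le k\le N$. We can enlarge the program so that $v$ becomes available when at least $k$ inputs in $I$ equal one.

Following \citet{Shamir1979}, let $\K$ be the smallest extension of $\F$ with at least $N$ elements, and choose distinct $a_1,\dots,a_N\in\K$. Add a new direct summand $\K^k$, viewed as a space over $\F$. For $i\in I$, enlarge $W_i$ by
\begin{equation*}
 T_i\coloneqq\K\cdot(1,a_i,\dots,a_i^{k-1}).
\end{equation*}
Add $y-v$ to $W_0$, where $y\coloneqq(0,\dots,0,1)\in\K^k$.

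Any $k$ of the spaces $T_i$ span $\K^k$, by the Vandermonde determinant. For fewer than $k$ of them, some monic polynomial of degree $k-1$ vanishes at the corresponding $a_i$. Its coefficients define a functional that annihilates these spaces and equals one at $y$. Hence $y$ lies in the sum of the available $T_i$ exactly when $\sum_{i\in I}x_i\ge k$.

An available vector belongs to $V$ only if its component in $\K^k$ cancels. It can use $y-v$ with a nonzero coefficient exactly when $y$ lies in that sum. The intersection of the new available space with $V$ is therefore $W(x)+\F v$ if the threshold is met and $W(x)$ otherwise. Several attachments use separate summands, so the same argument applies to all of them at once.

\begin{proof}[Proof of Proposition~\ref{prop:negations}]
Let $\mathcal M$ be the space of square matrices of the same size as $A_0$, and let $\mathrm{Id}$ be the identity matrix. In $V\coloneqq\mathcal M^{n+1}$, with positions numbered $0,\dots,n$, define $t\coloneqq(\mathrm{Id},0,\dots,0)$ and
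\begin{align*}
 W_0&\coloneqq\{(A_0B,B,\dots,B):B\in\mathcal M\},\\
 W_{i,b}&\coloneqq\{(bA_iB,0,\dots,-B,\dots,0):B\in\mathcal M\},\qquad b\in\{0,1\},
\end{align*}
where $-B$ occupies position $i$. A sum of vectors from $W_0,W_{1,x_1},\dots,W_{n,x_n}$ vanishes in positions $1,\dots,n$ exactly when all summands use the same $B$. Its component in position $0$ is then $A(x)B$. Thus
\begin{equation}
 t\in W_0+\sum_{i=1}^nW_{i,x_i}\iff\det A(x)\ne0.
 \label{eq:program}
\end{equation}

Set $h\coloneqq\lceil n^2/\epsilon\rceil$ and $N\coloneqq2h$. Start with the monotone program that has $W_i=W_{i,1}$ for $1\le i\le n$ and $W_i=0$ for $n<i\le N$. For each $i\le n$ and each vector in a basis of $W_{i,0}$, make a threshold attachment with $I=\{1,\dots,N\}\setminus\{i\}$ and threshold $h$. Finally, make an attachment for $t$ with $I=\{1,\dots,N\}$ and threshold $k\in\{h,h+1\}$. Let $f_k(x)\in\{0,1\}$ indicate acceptance by the resulting program.

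Write $|x|\coloneqq\sum_ix_i$. The functions $f_h$ and $f_{h+1}$ agree unless $|x|=h$. If $|x|=h$, then $f_h(x)=1$, and the attachments for $W_{i,0}$ are active exactly when $x_i=0$. By \eqref{eq:program}, $f_{h+1}(x)$ then indicates whether $A(x_1,\dots,x_n)$ is nonsingular. Consequently,
\begin{equation*}
 \E f_h-\E f_{h+1}
 =\Pr(|x|=h)\,\Pr\bigl(\det A(x_1,\dots,x_n)=0\bigm||x|=h\bigr).
\end{equation*}
The first factor equals $2^{-N}\binom Nh\ge1/(N+1)$. Conditional on $|x|=h$, the first $n$ bits are draws without replacement from a balanced urn. Their law is within $n^2/N\le\epsilon/2$ in total variation of the uniform law. Estimating both expectations within $\epsilon/(4(N+1))$ therefore gives $1-p(\mathbf A)$ within $\epsilon$.
\end{proof}

\section{Transversal matroids and uniform column sets}
\label{app:other}

\subsection{Transversal matroids}

\begin{proof}[Proof of Theorem~\ref{thm:transversal}]
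We replace vectors by neighborhoods. Fix $d$ right vertices. A \emph{type} $e$ is a set of right vertices with a rate $\lambda_e=k_e/R$. The sample is a bipartite graph $S$ with an independent Poisson number of left vertices of each type. Write $\nu(S)$ for its matching number.

\emph{Step 1: counting bases gives $\E\,\nu(S)$.} Direct sums of transversal matroids are transversal, so we may again assume an oracle with inverse polynomial relative error. Let $\mathcal N$ be the set of count vectors $(n_e)$ for which the graph has a perfect matching. Each has $\sum_en_e=d$. The probability of a perfect matching is
\begin{equation}
 e^{-\Lambda}\sum_{(n_e)\in\mathcal N}\prod_e\frac{\lambda_e^{n_e}}{n_e!}.
 \label{eq:perfect}
\end{equation}
For an integer $J>d^2$, form the graph with $Jk_e$ left vertices of type $e$. If its matching number is below $d$, then $\mathcal N$ is empty. Otherwise, its transversal matroid has $\sum_{\mathcal N}\prod_e\binom{Jk_e}{n_e}$ bases. Each product lies between $1-d^2/J$ and $1$ times $(JR)^d\prod_e\lambda_e^{n_e}/n_e!$. We can therefore compute \eqref{eq:perfect} to any inverse polynomial relative error.

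Add $D$ right vertices adjacent to every type. The new graph has a perfect matching exactly when $S$ has $d+D$ left vertices and $\nu(S)=d$. Summing over $D$ as in Proposition~\ref{prop:spanning} estimates $\Pr(\nu(S)=d)$. Next, a left vertex adjacent to every right vertex lowers $d-\nu(S)$ by one whenever this number is positive. The proof of Proposition~\ref{prop:codimension} thus applies with $q=z=0$ and with this one type in place of $G(d',\eta)$. It estimates $\E\,\nu(S)$.

\emph{Step 2: monotone formulas suffice.} Move the negations of the given formula to its leaves. The sorting network of \citet{AKS1983} has logarithmic depth and can be constructed in polynomial time. It therefore gives monotone formulas of polynomial size for all thresholds. With $N=2h$ as in Proposition~\ref{prop:negations}, replace $\neg x_i$ by the condition $\sum_{j\ne i}x_j\ge h$. Take the disjunction with $|x|\ge k$ for $k\in\{h,h+1\}$. The last paragraph of that proof applies to these two monotone formulas.

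\emph{Step 3: matchings evaluate a monotone formula.} Let $f$ be a monotone formula on $N$ inputs. After inserting unary gates, we may assume that the root is an OR gate, the children of OR gates are AND gates or leaves, and the children of AND gates are OR gates. Let $s$ be the number of nodes.

Choose positive integers $K$ and $L$. Give each OR gate $g$ a set $R_g$ of $K$ right vertices, and give each variable $i$ a set $U_i$ of $L$ right vertices. Each AND gate defines a type of rate $K$, adjacent to the sets $R_g$ of its parent and its children. Each variable $i$ defines a type of rate $L$, adjacent to $U_i$ and to $R_g$ for every OR gate that has a leaf labeled $i$ as a child. Let $n_i$ be the count of this type, and put $x_i\coloneqq\mathbf 1\{n_i>L\}$. Let $S'$ be $S$ with the right vertices of the root removed.

Suppose for now that each AND gate has exactly $K$ left vertices and that no $n_i$ lies strictly between $L$ and $L+sK$. Let $\mathcal T_x$ be the formula tree with its false leaves deleted. We claim that
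\begin{equation}
 \nu(S)=\sum_i\min\{n_i,L\}+K\nu(\mathcal T_x).
 \label{eq:blowup}
\end{equation}
For the lower bound, first match as many vertices as possible into each $U_i$. Then replace every edge of a maximum matching of $\mathcal T_x$ by $K$ disjoint edges. This is possible because each true variable has at least $sK$ spare vertices.

For the upper bound, take a minimum vertex cover of $\mathcal T_x$ that contains no variable leaf. Such a cover exists because a leaf can be replaced by its parent, and it has size $\nu(\mathcal T_x)$ by K\H{o}nig's theorem. Replace each gate in the cover by its $K$ vertices. Add $U_i$ if $x_i=1$, and add the $n_i$ left vertices of variable $i$ if $x_i=0$. The result is a vertex cover of $S$ whose size is the right-hand side of \eqref{eq:blowup}. The same argument proves \eqref{eq:blowup} for $S'$ and the tree with its root deleted.

We now use the standard leaf-removal recursion for matchings \citep{KarpSipser1981}. For a node $v$ of $\mathcal T_x$, let $b(v)\in\{0,1\}$ be the drop in the matching number of its subtree when $v$ is deleted. Then $b(v)=1$ exactly when some child $v'$ has $b(v')=0$. A true leaf has $b=0$. By induction, an OR gate is true exactly when $b=1$, and an AND gate is true exactly when $b=0$. Thus $\nu(S)-\nu(S')=Kf(x)$.

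It remains to remove the two suppositions. Adding or deleting one left vertex changes each matching number by at most one, and the count of an AND gate differs from $K$ by at most $\sqrt K$ in expectation. Also, $0\le\nu(S)-\nu(S')\le K$ always holds. The Berry--Esseen bounds used in \eqref{eq:window} therefore show that $(\E\,\nu(S)-\E\,\nu(S'))/K$ differs from the acceptance probability of $f$ by at most
\begin{equation*}
 \frac{2s}{\sqrt K}+O\left(\frac{NsK}{\sqrt L}\right).
\end{equation*}
Choose first $K$ and then $L$ polynomially large, and apply Step~1 to $S$ and $S'$.
\end{proof}

\subsection{Uniform column sets}

\begin{proof}[Proof of Theorem~\ref{thm:rank}]
We first reduce determinant tests to uniform column sets. By Propositions~\ref{prop:bits} and~\ref{prop:negations}, it suffices to estimate $\E\rk S$ for a Poisson family with $m_0$ entries in $\F^d$. Choose the least $k\ge2$ for which $p\coloneqq2^{-k}\le\epsilon/(4m_0d)$, and take $\lceil\lambda_e/p\rceil$ copies of each $v_e$. For each copy $v$, introduce new coordinate vectors $u_1,\dots,u_{k-1}$ and replace $v$ by the $k$ columns
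\begin{equation*}
 u_1,\quad\dots,\quad u_{k-1},\quad v-u_1-\dots-u_{k-1}.
\end{equation*}
Any $k-1$ of these columns are independent in the new coordinates, and all $k$ sum to $v$. The rank of a set of columns is therefore the sum of two terms. The first is the sum over groups of $\min\{j,k-1\}$, where $j$ is the number of columns chosen from the group. The second is the rank of the vectors $v$ whose groups are chosen in full.

For a uniform set, the first term has expectation $k/2-p$ per group. Groups are chosen in full independently with probability $p$. By \eqref{eq:coins}, the second term has expectation within $2m_0pd\le\epsilon/2$ of $\E\rk S$. This proves one direction.

Conversely, let $M$ be a $d\times m$ matrix and put $M(x)\coloneqq M\operatorname{diag}(x)$. The desired expectation is $\sum_{k=1}^d\Pr(\rk M(x)\ge k)$. Let $P$ and $Q$ be matrices of variables, of sizes $k\times d$ and $m\times k$. For fixed $x$, the polynomial $\det(PM(x)Q)$ has degree at most $2k$ and is nonzero exactly when $\rk M(x)\ge k$. Draw the entries of $P$ and $Q$ independently from a set of at least $4d^2/\epsilon$ field elements, encoded by bits as in \S\ref{subsec:tests}. By the Schwartz--Zippel lemma, $PM(x)Q$ is nonsingular with probability within $\epsilon/(2d)$ of $\Pr(\rk M(x)\ge k)$. It is nonsingular exactly when
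\begin{equation*}
 \begin{pmatrix}
  \mathrm{Id}_m&0&-Q\\
  -M(x)&\mathrm{Id}_d&0\\
  0&P&0
 \end{pmatrix}
\end{equation*}
is nonsingular. This block matrix is affine in all the bits, so it defines a determinant test. Estimating each of the $d$ tests within $\epsilon/(2d)$ completes the proof.
\end{proof}

\end{document}
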